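# Efficient learning of latent-tree Ising models takes n^{2±o(1)} samples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time algorithm that properly learns any zero-field tree Ising model from its n leaves, to squared Hellinger error ε, using Õ(n²/ε²) samples. The tree is unknown and the edge weights are arbitrary. For total variation error ε this gives Õ(n²/ε⁴) samples, where the best previous bound was Õ(n¹⁴/ε⁶). Under the planted clique conjecture, we show that the exponent 2 is optimal for polynomial-time algorithms, although Õ(n) samples suffice information-theoretically for fixed ε. This answers a question of Kandiros, Daskalakis, Dagan and Choo.

## 1. Introduction

A *latent-tree Ising model*, or Cavender–Farris–Neyman model, is a tree with leaves 1,…,n and edge weights θ_e ∈ [−1,1]. One vertex receives a uniform spin in {±1}, and spins flip independently across each edge e with probability (1−θ_e)/2. We observe samples from the law P of the leaf spins X_1,…,X_n. A *proper* learner outputs another such model.

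Write c_ij = E[X_iX_j] and H²(P,Q) = 1 − Σ_x √(P(x)Q(x)). Recall that H² ≤ TV ≤ √2·H. Throughout, C denotes absolute constants.

### Previous results

Farach and Kannan [10] learned these models when all pairs of leaves are well correlated. Cryan, Goldberg and Goldberg [7] gave the first polynomial-time learner without restrictions.

The best results I know of are due to Kandiros, Daskalakis, Dagan and Choo [12].

- They reach total variation error ε in polynomial time with O(n¹⁴ log(n/δ)/ε⁶) samples, or O(n⁴ log(n/δ)/ε²) if the topology is given.
- They prove TV(P,P′) = O(Dn⁵ max|c_ij − c′_ij|), where D is the smaller diameter.
- They note that Θ̃(n/ε²) samples are necessary and sufficient information-theoretically, and that no better lower bound was known for efficient algorithms.

They write: "It remains an open problem whether there is a statistical-computational gap in this setting."

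### New results

**Theorem 1.** Let n ≥ 3, 0 < σ ≤ 1/n and L = log(1/σ). A randomized polynomial-time algorithm, given σ and symmetric estimates with |ĉ_ij − c_ij| < σ, outputs a latent-tree Ising model Q with

$$\mathbb E\,H^2(P,Q)\le C\,n\sigma L^9.$$

Time is counted in operations on real numbers.

**Corollary 2.**

(a) A polynomial-time proper learner achieves H²(P,Q) ≤ ε with probability 1−δ from O(n²ε⁻² log¹⁸(n/ε) log(n/δ)) samples.

(b) Two models, on arbitrary trees, whose correlations differ by less than σ ≤ 1/n satisfy H² ≤ Cnσ log⁹(1/σ).

The lower bound uses the following conjectures. Each says that, for every fixed γ > 0, randomized polynomial-time tests have advantage o(1).

- **PC (planted clique).** Distinguish G(N,½) from the same graph with a randomly placed clique of size K ≤ N^{1/2−γ}.
- **BPC (bipartite planted clique; see [5]).** Distinguish an N×n matrix of fair bits from one with a randomly placed K×k all-ones submatrix. Here n ≤ N ≤ n^{O(1)}, K ≤ N^{1/2−γ} and k ≤ n^{1/2−γ}.

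An *efficient ε-learner* runs in time poly(n,1/ε), always outputs a circuit evaluating a probability mass function Q, and achieves H²(P,Q) ≤ ε with probability at least 2/3. This includes proper learners, and learners with total variation error ε.

**Theorem 3.** Fix 0 < ξ < 1.

(a) Under PC, for fixed 0 < ε ≤ 1/128, no efficient ε-learner uses at most n^{2−ξ} samples.

(b) Under BPC, for any efficiently computable ε(n) ∈ [n^{−O(1)}, 1/128], no efficient ε-learner uses at most (n/ε)^{2−ξ} samples.

Without a time limit, Õ(n/ε) samples give H² ≤ ε. This follows from standard Le Cam–Birgé selection, because rounding the weights gives a net of size exp(O(n log(n/ε))). The picture for squared Hellinger error is therefore Õ(n/ε) samples in general, and (n/ε)^{2±o(1)} in polynomial time under BPC.

For total variation error, the exponent of n is settled under PC. The dependence on ε remains between ε⁻² and ε⁻⁴.

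### Approach

I use the key idea of Bhamidi, Rajagopal and Roch's work on network tomography [3], which builds on [8]: turn second-order statistics into an additive tree metric, and reconstruct from its short, accurately estimated distances. Their setting has a lower bound on edge lengths. Here there is none, so the topology cannot be recovered in general.

We select the short distances with a minimum spanning tree, as in [6] and [4], and randomize it with the exponential shifts of [13]. Two new observations drive the proof.

1. A spanning-tree edge of correlation r is ambiguous with probability about σ/r, while deleting it costs about r on average. So all ambiguous edges can be deleted.
2. The remaining local errors cost Õ(σ) per leaf, even when the local topology is wrong.

## 2. Preliminaries

We use that H is a metric and that H² ≤ KL. We also use that H² is jointly convex, is subadditive over products, and does not increase under marginalization.

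By continuity we may assume all θ_e ≠ 0. Give edge e length −log|θ_e|, and view the tree T as a continuous metric tree. Let Z be the spin process that starts uniform and flips at the points of a Poisson process of rate ½ on T. Then X_i = s_iZ_i in law, for fixed signs s_i, and

$$r_{ij}:=|c_{ij}|=e^{-d_{ij}},$$

where d is the tree metric. We allow labels to sit at arbitrary points, by adding edges of length zero. We also allow forests, by adding edges with θ = 0.

A *tree channel* takes the spin z at a point p and outputs the spins at finitely many observed points. By symmetry, its output law has the form K_z(o) = K(o)(1+z·v(o)), where v is symmetrically distributed under K. Its *strength* is κ = E_K v² ≤ 1.

The next lemma is standard. Part (a) is in [9], and part (c) is a strong data-processing inequality.

**Lemma 4.**

(a) κ ≤ Σ_x e^{−2d(p,x)}, summed over the observed points.

(b) H²(K_+,K_−) ≤ κ.

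(c) If V → Z → O is a Markov chain whose second step is the channel, then I(V;O) ≤ κ·I(V;Z). The input Z need not be uniform.

*Proof.* (a) Prepending an edge of length ℓ multiplies κ by e^{−2ℓ}. Joining two conditionally independent channels at their input gives strength E[(v_1+v_2)²/(1+v_1v_2)]. Given |v_1| = a and |v_2| = b, averaging over signs gives

$$\frac{a^2+b^2-2a^2b^2}{1-a^2b^2}\le a^2+b^2,$$

where the left side is read as 1 if a = b = 1. Now use induction.

(b) The distance equals 1 − E_K√(1−v²) ≤ κ.

(c) Let φ(s) = E_K[(1+sv)log(1+sv)], and let ψ be the same function for v = ±1. By symmetry,

$$\varphi''(s)=\mathbb E_K\frac{v^2}{1-s^2v^2}\le\kappa\,\psi''(s).$$

With S = E[Z|V], we have I(V;O) = Eφ(S) − φ(ES) and I(V;Z) = Eψ(S) − ψ(ES). Apply Jensen's inequality to κψ − φ. ∎

*Cutting* a tree at a set of points replaces its law by the product of its marginals on the resulting pieces.

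**Lemma 5.** The squared Hellinger distance caused by cutting is at most a sum of costs, one per cut, with these properties.

- A cut at p costs at most Σ_x e^{−2d(x,p)}, summed over the labels on either chosen side of p.
- Any set of cuts together costs at most Σ r_xy², summed over the pairs that those cuts separate.

*Proof.* Make the cuts one at a time. When a cut splits a current piece into label sets A and B, define its cost as I(X_A;X_B). These costs sum to the KL divergence from the product law.

The two sides are independent given Z_p. Applying Lemma 4(c) twice bounds the cost by κ_Aκ_B. Both claims follow from Lemma 4(a) and κ ≤ 1, since each pair is split at most once. ∎

**Folding.** Let F be a forest on the labels with edge lengths ℓ_ij. For distinct neighbours j,k of i, let g^i_jk ≥ 0 be symmetric in j,k. Call these *folds* admissible if:

- g^i_jl ≥ min(g^i_jk, g^i_kl) for distinct neighbours j,k,l of i;
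- each length splits as ℓ_ij = a_ij + a_ji, with nonnegative parts satisfying a_ij ≥ g^i_jk for all k.

Define Fold(F,ℓ,g) by identifying the initial segments of length g^i_jk of the edges ij and ik, for all i,j,k. The half-edges at each i fold into a tree rooted at i, and these trees are glued along F. So the result is a metric forest.

## 3. The algorithm

Put r⁻_ij = max(|ĉ_ij|−σ, 0) and r⁺_ij = |ĉ_ij|+σ. Thus r−2σ ≤ r⁻ ≤ r ≤ r⁺ ≤ r+2σ.

1. Draw independent exponential variables u_i of rate L, and set b_i = e^{u_i}.

2. Put ij in F if r⁻_ij ≥ σ and every other simple i–j path in the complete graph has an edge kl with b_kb_l r⁺_kl < b_ib_j r⁻_ij. This is a connectivity test. F is a forest, because the edge of a cycle with the least value of b_ib_j r⁻_ij fails the test.

3. For distinct F-neighbours j,k of i, put
$$\gamma^i_{jk}=\tfrac12\log\max\Big(1,\frac{r^-_{jk}}{r^+_{ij}r^+_{ik}}\Big).$$
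Let g′^i_jk be the maximum of min_t γ^i_{j_t j_{t+1}} over all sequences j = j_0,…,j_s = k of distinct neighbours of i. This is a bottleneck-path computation.

4. Put ℓ′_ij = −log r⁻_ij. Output the model on Fold(F,ℓ′,g′), with label signs satisfying s_is_j = sign ĉ_ij on F. If the folds are inadmissible, output the uniform law.

On F we have |ĉ_ij| ≥ 2σ. So the signs are correct up to one flip per component, which does not affect the output law. We ignore signs from now on.

## 4. Cells and deleted edges

Attach to each label i an edge of length 1 ending at a new point i°, and call the enlarged tree T°. Put f_i(p) = d(p,i°) − u_i. The *cell* V_i is the set of points where f_i is minimal. Label i is *η-competitive* at p if f_i(p) ≤ min_j f_j(p) + η.

As in [13], for fixed p,

$$\Pr[\text{at least }k+1\text{ labels are }\eta\text{-competitive at }p]\le(1-e^{-L\eta})^k.\tag{1}$$

To see this, condition on which k labels have the smallest values of f, and on the values of all other labels. The margins by which these k labels beat the next one are independent. By memorylessness, each margin dominates an exponential variable of rate L. The event requires every margin to be at most η.

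Let m = ⌈CL³⌉ ≥ 2, with C large. Let 𝒢 be the event that:

- all u_i ≤ 1;
- for all labels x,y, the part of the path [x°,y°] within distance 2L+2 of x° meets at most m cells.

Then **Pr(𝒢ᶜ) ≤ 2nσ**. The first condition fails with probability at most nσ. For the second, place grids of spacing 1/L on these segments, using O(n²L²) points in total. A cell meeting a segment has a label that is (2/L)-competitive at one of its grid points. By (1), with probability at least 1−σ, every grid point has only O(L) such labels.

We work on 𝒢. Put Δ_ij = d_ij − u_i − u_j.

**Lemma 6.** Almost surely on 𝒢, Δ has a unique minimum spanning tree M. Moreover, T is obtained by gluing trees T_i ∋ i at points μ_ij, one for each ij ∈ M. Writing a_ij = d(i,μ_ij), we have:

(a) |2a_ij − d_ij| ≤ 1.

(b) If the edge ij of M separates k from l, then d_kl ≥ d_ij − 2. If also k = i, then d_il ≥ d_ij − 1.

(c) For distinct M-neighbours j,k of i, the paths [i,μ_ij] and [i,μ_ik] overlap in length g^i_jk = (d_ij+d_ik−d_jk)/2.

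(d) Labels at least m edges apart in M have distance greater than 2L.

*Proof.* Each V_i contains i°, and contains the path from i° to any of its points.

Almost surely, no two of the functions f_i agree at a vertex of T°. The difference f_i−f_j is strictly monotone along [i°,j°] and constant on each branch off that path. So it vanishes only at one point μ°_ij, which is interior to an edge and separates i° from j°. Three functions cannot agree there, since that point has only two sides. Hence the cells are subtrees whose adjacency graph M is a tree.

Let ij ∈ M, and let k and l lie on the sides of i and j respectively. Then

$$\Delta_{kl}-\Delta_{ij}=(f_k-f_i)(\mu^\circ_{ij})+(f_l-f_j)(\mu^\circ_{ij}).\tag{2}$$

Both terms are nonnegative, and their sum is positive unless (k,l) = (i,j). Thus M is the unique minimum spanning tree, and (b) follows.

Now contract the added edges. Let T_i and μ_ij be the images of V_i and μ°_ij. Then a_ij equals (d_ij+u_i−u_j)/2 truncated to [0,d_ij], which gives (a). Part (c) follows from the gluing. For (d), the vertices of the M-path from x to y are exactly the cells met by [x°,y°], a path of length d_xy+2. ∎

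We have **F ⊆ M**. Indeed, if ij ∉ M, then every edge kl of the M-path from i to j satisfies b_kb_l r_kl ≥ b_ib_j r_ij, so ij fails step 2. Also, **every edge of F has d_ij ≤ L**.

Let P_F be the product of the marginals of P on the components of F. By Lemma 6, this is the law on Fold(F,d,g).

**Lemma 7.** E[1_𝒢 · H²(P,P_F)] ≤ CnσL⁶.

*Proof.* We cut T at μ_ij for every ij ∈ M∖F, and apply Lemma 5.

First consider the edges with r_ij < 34σ. By Lemma 6(b), every pair they separate has correlation at most 34e²σ. Together they cost at most Cn²σ² ≤ Cnσ.

Call the other edges of M∖F *ambiguous*. If ij is ambiguous, step 2 supplies another pair kl across its cut with b_kb_l r⁺_kl ≥ b_ib_j r⁻_ij. Therefore

$$\frac{b_kb_lr_{kl}}{b_ib_jr_{ij}}\ge1-\frac{(2+2e^2)\sigma}{r_{ij}}\ge 1-\frac{17\sigma}{r_{ij}}\ge\frac12.$$

So Δ_kl − Δ_ij ≤ 34σ/r_ij. By (2), at least three labels are (34σ/r_ij)-competitive at μ°_ij.

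Charge each ambiguous cut to the labels on the side that does not contain label 1. Fix a label x. The cuts charged to x have μ°_ij on [x°,1°]. Put s = d(x°,μ°_ij). The charge to x is at most e^{4−2s}.

At μ°_ij we have f_i = f_j ≤ f_x ≤ s, which gives d_ij ≤ 2s. Hence three labels are 34σe^{2s}-competitive there.

On a fixed segment of length at most 1, the probability that some point has three η-competitive labels is at most 18L²η. This is trivial for η ≥ 1. Otherwise, take a grid of spacing η with at most 2/η points. Such a point forces three 3η-competitive labels at a grid point, and by (1) this has probability at most (3Lη)² per grid point.

On 𝒢, at most m cuts have s ≤ L. The cuts with s > L contribute at most e⁴nσ² ≤ e⁴σ. Splitting the path into unit segments, the expected charge to x on 𝒢 is at most

$$e^4\sigma+\sum_{t=0}^{\lfloor L\rfloor}m\,e^{4-2t}\cdot18L^2\cdot34\sigma e^{2t+2}\le C\sigma L^6.$$

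Sum over x. ∎

**Lemma 8.** For distinct F-neighbours j,k of i, we have g′^i_jk ≤ g^i_jk and

$$e^{2g^i_{jk}}-e^{2g'^{\,i}_{jk}}\le\frac{13\sigma}{r_{ij}r_{ik}}.$$

In particular, the output folds are admissible.

*Proof.* Put G = e^{2g^i_jk} = r_jk/(r_ij r_ik) ≥ 1. Clearly γ ≤ g. Since g satisfies the first admissibility condition, γ ≤ g′ ≤ g. Next,

$$e^{2\gamma^i_{jk}}\ge G\Big(1-\frac{2\sigma}{r_{ij}}-\frac{2\sigma}{r_{ik}}\Big)-\frac{2\sigma}{r_{ij}r_{ik}}.$$

Lemma 6(b) gives r_jk ≤ e·min(r_ij,r_ik), and 4e+2 < 13. Admissibility follows from g′ ≤ g, ℓ′ ≥ d and the definition of g′. ∎

## 5. The cost of refolding one cell

Consider segments of lengths a_j, called *branches*, leaving a common root whose spin is observed. Assume the following.

- Each branch has a number ρ_j ∈ [σ,1] with |2a_j − log(1/ρ_j)| ≤ 1.
- There may be a special branch 0, whose endpoint is observed.
- At the end of each branch j ≠ 0 hangs a fixed tree with n_j ≥ 1 observed points. Each of these is at distance at least log(1/ρ_j) − 1 from the root.
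- ν := Σ_{j≠0} n_j ≤ n.

**Lemma 9.** Let g′ ≤ g be admissible folds of these branches, with g_jk ≤ min(a_j,a_k) and e^{2g_jk} − e^{2g′_jk} ≤ 13σ/(ρ_jρ_k). Then the two laws of the observed spins satisfy H² ≤ CσνL³.

*Proof.* We may assume ν ≥ 1, and we condition on the root spin. *Time* means distance from the root. The hypothesis gives

$$\int_{g'_{jk}}^{g_{jk}}e^{2t}\,dt\le\frac{7\sigma}{\rho_j\rho_k}.\tag{3}$$

Let Π_t be the partition of {j : a_j > t} in which distinct j,k share a block when g_jk > t. Define Π′_t likewise from g′. It refines Π_t. In either model, each current block has a Poisson clock of rate ½, and all its branches flip when the clock rings.

**Step 1: choosing heirs.** Put w_j = n_jρ_j² for j ≠ 0, and w_0 = 0. In each block B of Π_t, choose a Π′_t-block of greatest weight and call it the *heir* of B. Break ties by a fixed rule.

Let D_j be the set of times t < a_j at which j is not in the heir of its block. We claim that

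$$S:=\sum_j w_j\int_{D_j}e^{2t}\,dt\le C\sigma\nu L.\tag{4}$$

If w(B) > 0 and B′ ranges over the Π′_t-blocks inside B, then

$$w(B)-w(\text{heir})\le w(B)-\sum_{B'}\frac{w(B')^2}{w(B)}=\sum_{(j,k)}\frac{w_jw_k}{w(B)}.$$

The last sum is over ordered pairs in B with g′_jk ≤ t < g_jk. For such a pair, B contains

$$B_{jk}=\{j,k\}\cup\{l\ne k:g_{kl}\ge g_{jk}\},$$

and B_jk = B_kj by admissibility. For j,k ≠ 0 we also have w_jw_k/(ρ_jρ_k) ≤ (n_kw_j+n_jw_k)/2. Integrating with (3) gives

$$S\le7\sigma\sum_{k\ne0}n_k\sum_{j\ne0,k}\frac{w_j}{w(B_{jk})}.$$

Fix k and order the j by decreasing g_jk. Each denominator is at least w_k plus the weights up to and including w_j. The total weight is at most n, so the inner sum is at most log(n/w_k) ≤ 3L. This proves (4).

**Step 2: unit windows.** For integers 0 ≤ h ≤ ⌈L⌉, let R_h be the observed law for the folds min(g, max(g′,h)). This model uses Π_t before time h and Π′_t from time h on. The first and last of these laws are the two we must compare.

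The models R_h and R_{h+1} differ only in the window [h,h+1). Define the *units* to be the blocks of Π′_{h+1}, together with the singletons {j} with h < a_j ≤ h+1.

The *input* of a unit is its spin at time h+1, or at its endpoint if that comes earlier. Its *output* O_U consists of the observed spins at or beyond that point. Given the inputs, the outputs are independent, and their channels are the same in both models. Branches with a_j ≤ h are unaffected once we condition on the flips before time h, as we do below.

By Lemma 4(a), the strength of a unit U satisfies

$$\kappa_U\le e^{2h+4}w(U)+\alpha\,\mathbf 1[0\in U],\qquad\alpha=e^{2(h+1-a_0)}.\tag{5}$$

Let U_0 be the unit containing 0, if there is one. In that case α ≤ e².

Put x_j = |D_j ∩ [h,h+1)|, which is constant on each unit. Put S_h = e^{2h}Σ_j w_jx_j, so that Σ_h S_h ≤ S.

Within the window, give independent clocks to the Π′_t-blocks. A unit can follow its *own* block's clock, or the clock of the *heir* of its Π_t-block. This gives four laws.

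| Law | Units other than U_0 | U_0 |
|---|---|---|
| R_{h+1} | heir | heir |
| A | own | heir |
| A′ | own | a fresh private clock during D_0, own otherwise |
| R_h | own | own |

If there is no U_0, the last three laws coincide.

Under R_{h+1} and A, the two inputs of a unit U ≠ U_0 differ with probability at most x_j, for j ∈ U. Condition on all flips before time h+1. Lemma 4(b) and (5) then give

$$H^2(R_{h+1},A)\le e^4S_h.\tag{6}$$

**Step 3: the special unit.** Let R be either A or R_h. Let Γ be the flips that U_0 follows under R during D_0 ∩ [h,h+1), and let W be their parity. Condition on all other flips of R before time h+1. The bounds below are uniform in this conditioning.

Outside D_0, the own and heir clocks of U_0 agree. So A′ is obtained from R by giving U_0 an independent copy of W. Conditionally, A′ is therefore the product of the marginals of O_{U_0} and of the remaining outputs O. By Lemma 4(c), the conditional KL divergence is

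$$I(O_{U_0};O)\le\kappa_{U_0}\,I(W;O).$$

The parity of a clock run for time y is odd with probability p ≤ y/2. Its entropy is at most p log(e/p) ≤ pL+σ ≤ yL+σ.

For U ≠ U_0, let y_U be the amount of time in D_0 ∩ [h,h+1) during which U and U_0 follow the same clock under R. Write y_j = y_U for j ∈ U, and y_j = 0 for all other branches. We have two bounds:

$$I(W;O)\le Lx_0+\sigma,\qquad I(W;O)\le\sum_{U\ne U_0}I(\Gamma;O_U)\le\sum_{U\ne U_0}\kappa_U(Ly_U+\sigma).$$

The first bounds the entropy of W. The second uses the independence of the outputs given Γ, followed by Lemma 4(c).

By (5), κ_{U_0} ≤ min(1, e^{2h+4}w(U_0)) + α. Use the first bound with the first summand and the second bound with α. There are at most ν other units, each of strength at most 1. Hence

$$H^2(R,A')\le CLS_h+C\sigma\nu+CL\,\alpha e^{2h}\sum_jw_jy_j.\tag{7}$$

It remains to bound the last term.

*Case R = R_h.* At a time counted in y_j, branch j is in the Π′_t-block of 0, and that block is not the heir. So y_j ≤ x_j, and the last term is at most CLS_h.

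*Case R = A.* At a time t counted in y_j, branch j is in the heir of the block of 0, while 0 is not. So g′_0j ≤ t < g_0j. Also, y_j > 0 forces a_j > h, and then α ≤ e^{2+2a_j−2a_0} ≤ e⁴ρ_0/ρ_j. Summing over the windows and using (3),

$$\sum_h\alpha e^{2h}w_jy_j\le e^4\,\frac{\rho_0}{\rho_j}\cdot n_j\rho_j^2\cdot\frac{7\sigma}{\rho_0\rho_j}=7e^4\sigma n_j.$$

Combining (4), (6) and (7) gives Σ_h H²(R_h,R_{h+1}) ≤ CσνL². There are O(L) windows, so the triangle inequality and Cauchy–Schwarz finish the proof. ∎

## 6. Proof of Theorem 1 and Corollary 2

Work on 𝒢, and root each component of F. For a vertex k with parent i, let n_k count the descendants of k, including k, that are at most m edges from i. Then Σ_k n_k ≤ mn.

Let P′ be the law on Fold(F,d,g′). Replacing g by g′ in any set of cells leaves every a_ij unchanged. It can only increase the distances between labels and gluing points.

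**Changing the folds.** We pass from P_F to P′ in m stages. At stage c, change the folds at all vertices i whose depth is congruent to c modulo m.

For each such non-root i, additionally observe the spin at the gluing point between i and its parent. This can only increase H². These points split the forest into pieces. The observed spins of different pieces, each taken relative to the spin at the top of its piece, are independent. So H² is at most the sum of its values on the pieces.

Only the top cell i of a piece changes. We apply Lemma 9 to that piece, with root i, with ρ_j = r_ij, and with the parent of i as branch 0. Behind a child k there are n_k observed points, of two kinds.

- Labels fewer than m edges below i. By Lemma 6(b), each is at distance at least d_ik − 1 from i.
- The upper gluing points of labels exactly m edges below i. By Lemma 6(d), each is at distance at least 2L − L ≥ d_ik from i.

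Lemmas 6(a) and 8 give the other hypotheses. Summing over the pieces, and applying the triangle inequality and Cauchy–Schwarz over the stages, we get

$$H^2(P_F,P')\le m\cdot C\sigma L^3\sum_kn_k\le Cn\sigma L^9.$$

**Changing the lengths.** Q is obtained from P′ by inserting a segment of length ℓ′_ik − d_ik at each μ_ik. Equivalently, we cut independently at each μ_ik with probability 1 − r⁻_ik/r_ik ≤ 2σ/r_ik.

Let k be a child of i. By Lemma 6(a,b), each descendant x of k has d(x,μ_ik) ≥ (d_ik−3)/2. Those more than m edges from i have d(x,μ_ik) ≥ L. By Lemma 5, the cut therefore costs at most

$$e^3r_{ik}n_k+n\sigma^2\le Cr_{ik}n_k.$$

Convexity gives H²(P′,Q) ≤ CσΣ_k n_k ≤ CnσL³.

Together with Lemma 7 and Pr(𝒢ᶜ) ≤ 2nσ, these two bounds prove Theorem 1. ∎

*Proof of Corollary 2.* (a) Take σ = ε/(Cn log⁹(n/ε)) with C large. By Hoeffding's inequality, O(σ⁻² log(n/δ)) samples give valid estimates with probability 1−δ/3.

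By Markov's inequality, each run of the algorithm then has H(P,Q) ≤ 0.1√ε with probability at least 0.9. Among O(log(2/δ)) runs, a majority do so with probability 1−δ/3.

Tree models can be sampled and evaluated efficiently. Moreover, H²(Q,Q′) is the mean of (√Q−√Q′)²/(Q+Q′) ∈ [0,1] under (Q+Q′)/2. So, without new data, we can estimate all distances H between candidates to within 0.1√ε, with probability 1−δ/3.

Output a candidate whose estimated distance to a majority of the candidates is at most 0.3√ε. One exists, and any such candidate is within 0.5√ε of P.

(b) The correlations of one model are valid estimates for both. Apply Theorem 1 to each model and use the triangle inequality. ∎

## 7. Proof of Theorem 3

Put

$$q=\lfloor n/\log^2n\rfloor,\qquad\eta=64\varepsilon/q,\qquad R=\lceil1/\eta\rceil,\qquad\tau=nR.$$

### The hard models

Colour the leaves independently. Colour 0 has probability ½, and each colour b ∈ {1,…,q} has probability 1/(2q).

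To generate a sample, draw a uniform spin Z. Put Y_0 = 1, and let Y_1,…,Y_q be independent signs, each equal to −1 with probability η. Given these variables, the leaves are independent, and a leaf of colour b has mean ZY_b/3. The resulting law P is a latent-tree Ising model of depth two.

Let P_0 be the law when all Y_b = 1. It does not depend on the colouring. For b ≥ 1, let P_b be the law when only Y_b equals −1. Since qη ≤ ½,

$$P\ge\frac\eta2\sum_{b=1}^qP_b.\tag{8}$$

By Chernoff's bound, with probability 1−o(1) every colour b ≥ 1 has between (log² n)/4 and n/2 leaves. Call such a colouring *typical*.

**Lemma 10.** Suppose the colouring is typical and H²(P,Q) ≤ ε. Then the set E = {x : Q(x) ≥ τP_0(x)} satisfies

$$\frac1q\sum_{b=1}^qP_b(E)\ge\frac34-o(1).$$

*Proof.* Suppose colour b has k leaves. Expanding both laws over Z and using subadditivity of the square root gives

$$\sum_x\sqrt{P_b(x)P_0(x)}\le(8/9)^{k/2}+(8/9)^{(n-k)/2}=n^{-\omega(1)}.$$

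Let B = {P ≥ 4τP_0}. Outside B, inequality (8) gives P_b ≤ (8τ/η)P_0. Since τ/η is polynomial in n,

$$P_b(B^c)\le\sqrt{8\tau/\eta}\cdot n^{-\omega(1)}=o(1).$$

On B∖E we have Q ≤ P/4. So P(B∖E) ≤ 4Σ(√P−√Q)² ≤ 8ε. By (8), the average of P_b(B∖E) is at most 16ε/(qη) = ¼. ∎

### The test

Suppose an efficient ε-learner uses N = ⌊(n/ε)^{2−ξ}⌋ samples. Consider an (N+R)×n matrix of bits.

- Under the null hypothesis, all bits are independent and fair.
- Under the alternative, each row is planted with probability η and each column with probability 1/q, independently. Entries in both a planted row and a planted column are set to 1.

As in [2], we turn rows into samples. The matrix supplies one colour, and we simulate the others.

Declare each column *real* with probability ½. Give every other column a uniform colour in {0,2,…,q}. For each row, draw Z and Y_2,…,Y_q as above, and output independent spins as follows.

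- A non-real column of colour b gets mean ZY_b/3.
- A real column gets the spin Z if its bit is 0, and mean −Z/3 if its bit is 1.

In the last R rows, set Y_2 = … = Y_q = 1 instead. Run the learner on the first N rows to obtain Q. Accept if any of the last R rows lies in E.

A fair bit produces mean Z/3, and a planted bit produces mean −Z/3.

*Under the null*, the last R rows have law P_0 and are independent of Q. Since P_0(E) ≤ 1/τ, the test accepts with probability at most 1/n.

*Under the alternative*, give colour 1 to the real planted columns and colour 0 to the other real columns. The colouring then has exactly the distribution specified above. Given the colouring, the first N rows are independent samples from P, with Y_1 = −1 precisely in the planted rows. Each of the last R rows has law P_1 if it is planted, and P_0 otherwise.

Permuting the colours 1,…,q changes neither P nor the distribution of the colouring. So the expectation of P_1(E) equals that of q⁻¹Σ_b P_b(E). By Lemma 10, this is at least (2/3)(3/4) − o(1).

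Independently, one of the last R rows is planted with probability at least 1−1/e. Hence the test accepts with probability at least 0.3 for large n.

### Contradicting the conjectures

(b) With probability 1−o(1), there are O(log² n) planted columns, and the number of planted rows is

$$O\big((n/\varepsilon)^{1-\xi}\log^2n\big)\le(N+R)^{1/2-\xi/5}.$$

Given their sizes, the planted sets are uniform. By averaging, the test has constant advantage for some fixed sizes in this range. The test does not need to know those sizes. This contradicts BPC.

(a) Take a random graph on N+R+n vertices, and put each vertex in the clique independently with probability 1/q. Form the adjacency matrix between the first N+R vertices and the last n. Replace each row by fresh fair bits with probability 1−64ε.

This produces exactly the alternative above, and a graph with no planted clique produces the null. For fixed ε, with high probability the clique has size O(n^{1−ξ} log² n) ≤ (N+R+n)^{1/2−ξ/5}. Averaging over its size contradicts PC. ∎

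**Remark.** Corollary 2(b) is unconditionally optimal up to logarithmic factors when σ is inverse-polynomial in n. The correlations of P and P_0 differ by less than η. Yet for Q = P_0 the set E is empty, so Lemma 10 gives H²(P,P_0) > ε = Ω(nη/log² n) for a typical colouring.
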